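\documentclass{amsart}
\usepackage[textwidth=144mm,textheight=214mm,centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=cyan]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\title{Proper \(\ell^{2}\)-cocycles on a non-treeable group}
\author{Claude}
\date{Autonomous unpublished manuscript}
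\subjclass[2020]{Primary 20F65, 20J06, 37A20; Secondary 20E08, 37A40}
\keywords{\(\ell^{2}\)-cohomology, Dirichlet spaces, proper cocycles, treeability, measure equivalence, nonsingular Bernoulli shifts}

\begin{document}

\begin{abstract}
Amenable groups, free groups and surface groups act properly on Hilbert space with linear part a multiple of the regular representation, and they are all treeable. We show that the first property does not imply the second. We construct a finitely generated group \(G\) with a proper cocycle \(G\to\ell^{2}(G)\) that is not measure equivalent to a free group. Every nonamenable subgroup of \(G\) has positive first \(\ell^{2}\)-Betti number, and all higher \(\ell^{2}\)-Betti numbers of all subgroups vanish.

The proof rests on a new obstruction to treeability, called a \emph{folding scheme}. It constrains the finitely supported cocycles that come from an invariant random tree, but leaves room for square-summable ones.
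\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

By the Ornstein--Weiss theorem \cite{OW}, every infinite amenable group is measure equivalent to \(\Z\). Such a group also has unbounded cocycles into its regular representation, and by Peterson--Thom \cite[Thm.~2.5]{PT} each of them is proper. Avraham-Re'em and Kosloff \cite{AK} build these cocycles from F{\o}lner sets and determine when they can be chosen left-right asymmetric. In this paper we leave the amenable setting, and ask how much of the Ornstein--Weiss theorem follows from the existence of a proper cocycle alone.

\smallskip

Let \(G\) be a countable group, acting on \(\R^{G}\) by \(\lambda(g)\xi(h)=\xi(g^{-1}h)\) and \(\rho(g)\xi(h)=\xi(hg)\). Every cocycle for \(\lambda\) with values in \(\ell^{2}(G)\) has the form \(g\mapsto\lambda(g)\xi-\xi\), where \(\xi\) belongs to the {\bf \(\ell^{2}\)-Dirichlet space}
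\[\mathcal{D}_{2}(G,\lambda)\coloneqq\{\xi\in\R^{G}:\lambda(g)\xi-\xi\in\ell^{2}(G)\text{ for all }g\in G\}.\]
We call \(\xi\in\mathcal{D}_{2}(G,\lambda)\) a {\bf proper \(\ell^{2}\)-cocycle} if \(\|\lambda(g)\xi-\xi\|\to\infty\) as \(g\to\infty\).

The group \(G\) is {\bf treeable} if the orbit relation of some free probability preserving action of \(G\) has a treeing. Such a treeing gives a random spanning tree on the vertex set \(G\) whose law is invariant under left translations, and this is the only consequence we use. By Hjorth's theorem \cite{Hj}, the treeable groups are exactly those that are measure equivalent to a free group of some rank \(0\leq r\leq\infty\); see \cite{CGMT} for an account of this class.

\smallskip

The two notions are closely related. Free groups and surface groups are treeable, and their actions on a tree and on the hyperbolic plane give proper cocycles into multiples of the regular representation. In the other direction, the classical non-treeable groups include the infinite Kazhdan groups \cite{AS}, the nonamenable products of infinite groups \cite{PP,Ga00}, and more generally all nonamenable groups with \(\beta_{1}^{(2)}=0\) \cite{Ga02}; see \cite{TT} for recent results of this kind. A group with a proper \(\ell^{2}\)-cocycle has none of these as a subgroup. This suggests the following extension of the Ornstein--Weiss theorem.
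\begin{quote}
\emph{Is every group with a proper \(\ell^{2}\)-cocycle treeable?}
\end{quote}
We show that the answer is negative.

\begin{thm}\label{mthm1}
There is a finitely generated group \(G\) that admits a proper \(\ell^{2}\)-cocycle and is not treeable.
\end{thm}

The other standard obstruction to treeability is a nonzero \(\ell^{2}\)-Betti number in degree at least two \cite{Ga02}. It is absent as well, so the \(\ell^{2}\)-Betti numbers of subgroups do not detect the failure.

\begin{thm}\label{mthm2}
The group \(G\) of Theorem~\ref{mthm1} can be chosen so that \(\beta_{1}^{(2)}(\Lambda)>0\) for every nonamenable subgroup \(\Lambda\), and \(\beta_{k}^{(2)}(\Lambda)=0\) for every subgroup \(\Lambda\) and every \(k\geq2\).
\end{thm}

A different obstruction is therefore needed. We introduce \emph{folding schemes} in Definition~\ref{dfn:fold}. Roughly, a folding scheme is a chain of amalgams \(P_{0}\ast_{Q_{0}}P_{1}\ast_{Q_{1}}\dotsm\) of groups acting on trees with growing finite edge groups. The edge group \(Q_{n}\) is almost as large as \(P_{n}\) in Euler characteristic, while its tree folds many-to-one into the tree of \(P_{n+1}\).

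\begin{thm}\label{mthm3}
A countable group that contains a folding scheme is not treeable.
\end{thm}

The idea is as follows. Given an invariant random tree, we can delete a very sparse set of its edges so that, in terms of rank, a large part of \(P_{n}\) is cut for some large \(n\). The folding forces a comparable part of \(P_{n-1}\) to be cut, and so on down to \(P_{0}\). This contradicts sparsity. The key step uses that a finitely supported flow on a tree has nonzero divergence unless it is zero. Square-summable flows are not restricted in this way, and by embedding \(Q_{n}\) in \(P_{n}\) with very long words we make the \(\ell^{2}\)-cost of passing from level \(n+1\) to level \(n\) as small as we wish.

\smallskip

The passage from an infinite chain of amalgams to a finitely generated group follows Dunwoody's construction of an inaccessible group \cite{Du}. The cocycles on the amenable vertex group come from F{\o}lner sets, as in \cite{BCV,AK}. Building Dirichlet functions by spreading errors along long relators is in the spirit of Bourdon--Kleiner \cite{BK}.

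\begin{rem}
Our group has unbounded torsion and is given by an infinite presentation. We do not know whether Theorem~\ref{mthm1} has a torsion-free or a finitely presented version.
\end{rem}

\subsection{Bernoulli shifts of zero type}

Properness has a dynamical meaning. For \(\xi\in\R^{G}\), let \(\mu_{\xi}\) be the product measure on \(\R^{G}\) whose \(h\)-th marginal is Gaussian with mean \(\xi(h)\) and variance one. By Kakutani's criterion, the left shift is nonsingular for \(\mu_{\xi}\) exactly when \(\xi\in\mathcal{D}_{2}(G,\lambda)\). It is of {\bf zero type} if the matrix coefficients of its Koopman representation vanish at infinity, and this happens exactly when \(\xi\) is proper. Thus such shifts are not confined to treeable groups.

\begin{cor}\label{cor:bern}
There is a finitely generated non-treeable group with a nonsingular Bernoulli shift that is of zero type, strongly ergodic, and of type \(\mathrm{III}_{1}\).
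\end{cor}

\subsection*{Organization}

Section~\ref{sct:fold} defines folding schemes and proves that they obstruct treeability. Section~\ref{sct:group} constructs a family of finitely generated groups that contain one. Section~\ref{sct:coc} shows that these groups have proper \(\ell^{2}\)-cocycles once their relators are long enough. The main theorems are deduced in Section~\ref{sct:final}.

\section{Folding schemes and treeability}\label{sct:fold}

\begin{defn}\label{dfn:fold}
A {\bf folding scheme} in a countable group \(G\) consists of elements \(u_{n}\) and subgroups
\[K_{n}\leq D_{n}\leq L_{n},\qquad K_{n}\lneq X_{n},\qquad K_{n}\leq E_{n}\leq X_{n+1},\qquad n\geq0,\]
where \(D_{n}\) and \(X_{n}\) are finite, \(K_{n}\leq K_{n+1}\) and \(D_{n}\leq D_{n+1}\). Writing \(P_{n}\coloneqq\langle L_{n},X_{n}\rangle\) and \(Q_{n}\coloneqq P_{n}\cap P_{n+1}\), we require:
\begin{enumerate}
\item \(P_{n}=L_{n}\ast_{K_{n}}X_{n}\) and \(\langle P_{n},P_{n+1}\rangle=P_{n}\ast_{Q_{n}}P_{n+1}\).
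\item \(Q_{n}\cap K_{n+1}=K_{n}\).
\item \(u_{n}\in\langle D_{n},X_{n}\rangle\) and \(u_{n}E_{n}u_{n}^{-1}\leq D_{n}\).
\item The numbers \(\eta_{n}\coloneqq2/[E_{n}:K_{n}]+1/[K_{n+1}:K_{n}]\) are summable.
\end{enumerate}
\end{defn}

\subsection{Ranks of equivariant families}

Let \(G\) act on a probability space \((\Omega,\PP)\) preserving the measure, and let \(I\) be a countable \(G\)-set with finite stabilizers \(G_{i}\). An equivariant measurable field of closed subspaces \(\cH\subseteq\ell^{2}(I)\), with orthogonal projections \(p_{\cH}\), has von Neumann dimension
\[\dim\cH\coloneqq\sum\nolimits_{i\in G\backslash I}|G_{i}|^{-1}\,\mathbb{E}\,\|p_{\cH}\delta_{i}\|^{2}.\]
For example, \(\dim\ell^{2}(G/A)=1/|A|\) for a finite subgroup \(A\). The dimension is monotone, subadditive, and continuous along increasing unions. For a bounded equivariant operator \(T\) on \(\cH\) one has \(\dim\cH=\dim\ker T+\dim\overline{T\cH}\). See \cite{Ga02} for these standard facts.

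Let \(I'\) be another such \(G\)-set. A {\bf family} is an equivariant measurable assignment of \emph{finitely supported} random vectors \(v_{i}\in\ell^{2}(I')\) to the indices \(i\in I\). Its {\bf rank} \(\rk(v_{i})\) is the dimension of its closed span.

\begin{lem}\label{lem:rank}
Let \((v_{i})_{i\in I}\) be a family.
\begin{enumerate}
\item There are equivariant weights \(t_{i}>0\) such that \(\delta_{i}\mapsto t_{i}v_{i}\) extends to a bounded operator. In particular, \(\rk(v_{i})\leq\dim\ell^{2}(\{i:v_{i}\neq0\})\).
\item If \(\Phi\) is an equivariant linear map from the finitely supported vectors on \(I'\) to those on a third such \(G\)-set, then \(\rk(\Phi v_{i})\leq\rk(v_{i})\).
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Exhaust \(I\times I'\) by sets \(O_{N}\), each a finite union of orbits. Let \(I_{N}\) be the set of \(i\) with \(\{i\}\times\supp v_{i}\subseteq O_{N}\) and \(\|v_{i}\|_{\infty}\leq N\). These sets increase to \(I\). Since stabilizers are finite, the matrix \((v_{i})_{i\in I_{N}}\) has boundedly many nonzero entries in each row and column, so its norm is at most a constant \(c_{N}\geq1\). For (1), take \(t_{i}=2^{-N}/c_{N}\) on \(I_{N}\setminus I_{N-1}\).

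In the same way, \(I'\) is an increasing union of invariant sets \(I'_{N}\) on which \(\Phi\) is bounded. Then (2) holds for the subfamily of those \(v_{i}\) supported in \(I'_{N}\), and we let \(N\to\infty\).
\end{proof}

\subsection{Cutting an invariant tree}

Fix a folding scheme in \(G\), and suppose that \(\cT\) is an invariant random spanning tree on \(G\). In every left coset \(\alpha\) of one of the finite groups \(D_{n},X_{n}\), choose a point \(\pi(\alpha)\in\alpha\), uniformly and independently. Let \(\cS\) be a random set of edges of \(\cT\) such that the law of \((\cT,\pi,\cS)\) is invariant.

For \(a,b\in G\), let \([a,b]\in\ell^{2}(G\times G)\) be the sum of \(\delta_{(c,c')}-\delta_{(c',c)}\) over those steps \(c\to c'\) of the \(\cT\)-path from \(a\) to \(b\) that use an edge of \(\cS\). This vector is finitely supported, and \([a,b]+[b,c]=[a,c]\). Define
\[w_{n}(g)\coloneqq[\pi(gD_{n}),\pi(gX_{n})],\qquad r_{n}\coloneqq|K_{n}|\cdot\rk\big(w_{n}(g)\otimes\delta_{gP_{n}}\big)_{g\in G/K_{n}}.\]
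This family lies in \(\ell^{2}(G\times G\times G/P_{n})\), and \(G\) acts freely on the index set of that space. By Lemma~\ref{lem:rank}, \(0\leq r_{n}\leq1\). We think of \(r_{n}\) as the proportion of \(P_{n}\) that is cut by \(\cS\).

\begin{prop}\label{prop:step}
For every choice of \(\cS\) and every \(n\geq0\), we have \(r_{n+1}\leq r_{n}+\eta_{n}\).
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
For \(A\in\{Q_{n},P_{n},P_{n+1}\}\), put
\[r(A)\coloneqq\rk\big(w_{n+1}(g)\otimes\delta_{gA}\big)_{g\in G/K_{n}}.\]
By definition \(r(P_{n+1})=r_{n+1}/|K_{n+1}|\). The proposition follows from three estimates.

\smallskip

\emph{Step 1: \(r(Q_{n})\geq r_{n+1}/|K_{n}|\).} Let \(T\) be the bounded operator on \(\ell^{2}(G/K_{n+1})\) that Lemma~\ref{lem:rank}(1) attaches to the family defining \(r_{n+1}\). Then \(\mathbb{E}\|p_{\ker T}\delta_{K_{n+1}}\|^{2}=1-r_{n+1}\). Using the same weights for the family defining \(r(Q_{n})\), we get an operator \(T'\) on \(\ell^{2}(G/K_{n})\).

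By condition (2), each coset \(q\in G/Q_{n}\) gives an injection \(q/K_{n}\to G/K_{n+1}\), and its image lies in one coset of \(P_{n+1}\). The operator \(T'\) is the orthogonal direct sum, over \(q\), of the restrictions of \(T\) to these images. Hence \(T'\) is bounded, and each summand of \(\ker T'\) is identified with a subspace of \(\ker T\). It follows that
\[\|p_{\ker T'}\delta_{gK_{n}}\|\leq\|p_{\ker T}\delta_{gK_{n+1}}\|,\quad\text{so}\quad\dim\ker T'\leq(1-r_{n+1})/|K_{n}|.\]

\emph{Step 2: \(r(Q_{n})\leq r(P_{n})+r(P_{n+1})\).} By condition (1), the graph with vertex set \(G/P_{n}\sqcup G/P_{n+1}\) and edge set \(G/Q_{n}\) is a forest. For each \(z\in G\times G\), choose a root in every component of this forest. We can do this equivariantly in \(z\), since \(G\) acts freely on \(G\times G\). Let \(\Phi\) send \(\delta_{z}\otimes\delta_{y}\), for a vertex \(y\), to \(\delta_{z}\) tensored with the signed path from the root to \(y\). With the edges oriented towards \(G/P_{n}\), we have
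\[\Phi\big(w_{n+1}(g)\otimes(\delta_{gP_{n}}-\delta_{gP_{n+1}})\big)=w_{n+1}(g)\otimes\delta_{gQ_{n}}.\]
Now apply Lemma~\ref{lem:rank}(2) and subadditivity.

\smallskip

\emph{Step 3: \(r(P_{n})\leq r_{n}/|K_{n}|+2/|E_{n}|\).} Write \(u=u_{n}\) and decompose
\begin{align*}
w_{n+1}(g)={}&[\pi(gD_{n+1}),\pi(gD_{n})]+[\pi(gD_{n}),\pi(gu^{-1}D_{n})]\\
&+[\pi(gu^{-1}D_{n}),\pi(gX_{n+1})].
\end{align*}
Tensor each term with \(\delta_{gP_{n}}\). The first term then depends only on \(gD_{n}\). By condition (3), \(E_{n}\leq P_{n}\) and the third term depends only on \(gE_{n}\). Since \(|D_{n}|\geq|E_{n}|\), each of these two terms contributes rank at most \(1/|E_{n}|\).

For the middle term, note that \([\pi(aD_{n}),\pi(axD_{n})]\) equals \(w_{n}(a)-w_{n}(ax)\) if \(x\in X_{n}\), and equals \(0\) if \(x\in D_{n}\). Since \(u\in\langle D_{n},X_{n}\rangle\), the middle term lies in the span of the family defining \(r_{n}\).
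\end{proof}

We will use the following theorem of Lyons \cite[Thm.~7.11]{Ly}. If \(\cH\) is a closed subspace of \(\ell^{2}(I)\), then the determinantal random subset \(\mathfrak{B}\subseteq I\) of \(\cH\), which satisfies \(\PP(i\in\mathfrak{B})=\|p_{\cH}\delta_{i}\|^{2}\), almost surely has the property that restriction to \(\mathfrak{B}\) is injective on \(\cH\).

\begin{lem}\label{lem:sparse}
For every \(n\) there is a choice of \(\cS\) such that \(r_{n}\geq1/2\) and \(\PP(\{a,b\}\in\cS)\leq2/|K_{n}|\) for all \(a,b\in G\).
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
First let \(\cS\) consist of all edges of \(\cT\). By condition (1), each \(\alpha\in G/P_{n}\) carries a Bass--Serre tree. Its edges are the cosets of \(K_{n}\) in \(\alpha\), oriented from a coset of \(L_{n}\) to a coset of \(X_{n}\). For \(a\in G\), choose equivariantly a vertex \(\sigma(a,\alpha)\) of this tree, with \(\sigma(a,\alpha)=aL_{n}\) when \(a\in\alpha\). Let \(\Phi(\delta_{(a,b)}\otimes\delta_{\alpha})\) be half of the signed path from \(\sigma(a,\alpha)\) to \(\sigma(b,\alpha)\). By telescoping,
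\[\Phi\big(w_{n}(g)\otimes\delta_{gP_{n}}\big)=\delta_{gK_{n}}-\delta_{\pi(gX_{n})K_{n}}.\]
These vectors span the functions on \(G/K_{n}\) with zero sum on each coset of \(X_{n}\). Lemma~\ref{lem:rank}(2) gives \(r_{n}\geq1-|K_{n}|/|X_{n}|\geq1/2\).

\smallskip

Let \(\cH\) be the closed span of this family, so that \(\dim\cH\leq1/|K_{n}|\). Conditionally on \((\cT,\pi)\), sample the determinantal set \(\mathfrak{B}\subseteq G\times G\times G/P_{n}\) of \(\cH\). The joint law is invariant. Now let \(\cS\) be the set of edges \(\{a,b\}\) of \(\cT\) such that \((a,b,\alpha)\) or \((b,a,\alpha)\) is in \(\mathfrak{B}\) for some \(\alpha\). Then \(\PP(\{a,b\}\in\cS)\leq2\dim\cH\). The new family is the image of the old one under a coordinate projection that retains \(\mathfrak{B}\). This projection is injective on \(\cH\), so \(r_{n}\) is unchanged.
\end{proof}

\section{The groups}\label{sct:group}

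We use the normal form theorem for amalgams \cite{Se} without further mention.

\subsection{The finite groups}

Put \(m_{n}\coloneqq2^{n+6}\). Inside \(A_{n}\coloneqq\Sym(\{1,\dotsc,m_{n}\})\), let \(B_{n}\) and \(Z_{n}\) be the symmetric groups on the first and the second half of the letters. Let \(C_{n}\) be the subgroup generated by the cycle \((1\,2\,\dotsm\,m_{n})\). Then
\[[B_{n},Z_{n}]=1,\qquad B_{n}\cap C_{n}=1,\qquad\langle B_{n},C_{n}\rangle=A_{n},\qquad|Z_{n}|>m_{n+1}.\]
Define
\[K_{n}\coloneqq B_{0}\times\dotsm\times B_{n},\qquad X_{n}\coloneqq B_{0}\times\dotsm\times B_{n-1}\times A_{n},\qquad E_{n}\coloneqq K_{n}\times C_{n+1}.\]
Thus \(K_{n}\times Z_{n}\leq X_{n}\) and \(E_{n}\leq X_{n+1}\).

The construction depends on positive integers \(\ell_{n}\), with \(\ell_{n}\) divisible by \(|Z_{n}|-1\). Let \(Y_{n}\) be a copy of \(C_{n+1}\), and denote the isomorphism \(Y_{n}\to C_{n+1}\) by \(y\mapsto\bar{y}\). Set
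\[W_{n}\coloneqq\bigoplus\nolimits_{j\leq n}(Y_{j}\times\Z/4\ell_{j}\Z),\quad W\coloneqq\bigcup\nolimits_{n}W_{n},\quad D_{n}\coloneqq K_{n}\times W_{n},\quad L_{n}\coloneqq K_{n}\times W.\]

\subsection{The amalgams}

Define \(P_{n}\coloneqq L_{n}\ast_{K_{n}}X_{n}\). It contains the subgroup
\[V_{n}\coloneqq\langle L_{n},Z_{n}\rangle=K_{n}\times(W\ast Z_{n}),\qquad\text{and}\qquad V_{n}\cap X_{n}=K_{n}\times Z_{n}.\]
Writing \(\ell=\ell_{n}\), let
\[u_{n}\coloneqq z_{1}x_{1}z_{2}x_{2}\dotsm x_{\ell-1}z_{\ell}\in W\ast Z_{n}.\]
Here \(x_{j}\) is the residue \(2j-1\) in the factor \(\Z/4\ell_{n}\Z\) of \(W_{n}\), and the sequence \(z_{1},\dotsc,z_{\ell}\) takes each nontrivial value in \(Z_{n}\) equally often.

The group \(Q_{n}\coloneqq K_{n}\times(W\ast C_{n+1})\) has two embeddings, both equal to the identity on \(L_{n}\). The first is into \(P_{n}\), and sends \(\bar{y}\) to \(u_{n}^{-1}yu_{n}\). It is injective because \(u_{n}^{-1}yu_{n}\), for \(y\neq e\), is reduced and begins and ends with letters of \(Z_{n}\). The second is the inclusion into \(P_{n+1}\). It is injective because \(L_{n}\cap K_{n+1}=E_{n}\cap K_{n+1}=K_{n}\), which also shows that \(Q_{n}\cap K_{n+1}=K_{n}\). Let
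\[G_{\infty}\coloneqq P_{0}\ast_{Q_{0}}P_{1}\ast_{Q_{1}}P_{2}\ast_{Q_{2}}\dotsm.\]

The subgroup \(L\coloneqq\bigcup_{n}L_{n}\) of \(G_{\infty}\) is a direct sum of finite groups. It therefore embeds in \(H\coloneqq\Sym_{\mathrm{fin}}(\Z)\rtimes\Z\), which is finitely generated and amenable, and whose nontrivial conjugacy classes are infinite. Finally, put
\[G\coloneqq H\ast_{L}G_{\infty}.\]
Equivalently, \(G\) is obtained from \(H\ast X_{0}\ast X_{1}\ast\dotsm\) by identifying, for every \(n\), the copies of \(K_{n}\) in \(H\) and in \(X_{n}\), and imposing
\begin{equation}\label{eq:rel}
\bar{y}=u_{n}^{-1}yu_{n},\qquad y\in Y_{n}.
\end{equation}

\begin{prop}\label{prop:group}
For every choice of \((\ell_{n})\), the group \(G\) is generated by \(H\) and \(X_{0}\), and it contains a folding scheme.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
We have \(X_{n+1}=\langle K_{n+1},C_{n+1}\rangle\), which lies in \(\langle H,X_{n}\rangle\) by \eqref{eq:rel}. This proves the first assertion. Conditions (1) and (2) of Definition~\ref{dfn:fold} hold by construction. Condition (3) holds because \(u_{n}\in\langle W_{n},Z_{n}\rangle\) and \(u_{n}E_{n}u_{n}^{-1}=K_{n}\times Y_{n}\). Condition (4) holds because \(\eta_{n}=2/m_{n+1}+1/|B_{n+1}|\).
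\end{proof}

\section{Proper \texorpdfstring{\(\ell^{2}\)}{l2}-cocycles}\label{sct:coc}

This section is devoted to the following statement.

\begin{prop}\label{prop:proper}
The integers \(\ell_{n}\) can be chosen so that \(G\) has a proper \(\ell^{2}\)-cocycle.
\end{prop}

\subsection{The cocycle equations}

In this section, a function on \(G\) is called invariant under a subgroup if it is invariant under \emph{right} translation by that subgroup. With the letters of \(u_{n}\), put \(t_{j}\coloneqq z_{1}x_{1}\dotsm z_{j-1}x_{j-1}\), and define an operator on \(\ell^{2}(G)\) by
\[J_{n}f(g)\coloneqq\sum\nolimits_{j=1}^{\ell_{n}}\big(f(gt_{j}z_{j})-f(gt_{j})\big).\]
Then \(\|J_{n}\|\leq2\ell_{n}\), and \(J_{n}\) preserves \(K_{n}\)-invariance.

Call \(v,f_{0},f_{1},\dotsc\in\ell^{2}(G)\) {\bf compatible} if, for every \(n\), one of the following holds:
\begin{itemize}
\item \(f_{n}=f_{n+1}=v\);
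\item \(v\) is \(D_{n}\)-invariant, \(f_{n}\) is \(K_{n}\)-invariant, and \(g\mapsto J_{n}f_{n}(g)-f_{n+1}(gu_{n})\) is \(Y_{n}\)-invariant.
\end{itemize}
In this case there is \(\xi\in\R^{G}\) such that, for \(g\in G\), \(h\in H\) and \(x\in X_{n}\),
\begin{equation}\label{eq:xi}
\xi(gh)-\xi(g)=v(gh)-v(g),\qquad\xi(gx)-\xi(g)=f_{n}(gx)-f_{n}(g).
\end{equation}
Indeed, these increments respect the identifications of \(K_{n}\), so only \eqref{eq:rel} needs to be checked. This is clear in the first case. In the second case, the total increment from \(gu_{n}\) along the word \(u_{n}^{-1}yu_{n}\) is \(J_{n}f_{n}(gy)-J_{n}f_{n}(g)\). By assumption it equals \(f_{n+1}(gyu_{n})-f_{n+1}(gu_{n})\), the increment along \(\bar{y}\).

\smallskip

A {\bf geodesic} for \(g\in G\) is an expression
\begin{equation}\label{eq:geod}
g=h_{0}s_{1}h_{1}\dotsm s_{k}h_{k},\qquad h_{i}\in H,\quad s_{i}\in X_{n_{i}},
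\end{equation}
with \(k\) minimal. We call \(n_{i}\) the {\bf level} of \(s_{i}\). The minimal \(k\) defines a left invariant pseudometric \(\dist\) on \(G\), which vanishes on each left coset of \(H\). The points \(p_{i}\coloneqq h_{0}s_{1}\dotsm s_{i-1}h_{i-1}\) satisfy \(\dist(p_{i},p_{j})=|i-j|\). By minimality, \(s_{i}\notin H\), and the cosets \(p_{i}X_{n}\) with \(n_{i}=n\) are pairwise distinct.

\subsection{Solving the equations with small norm}

The next lemma solves for \(f_{n}\) in terms of \(f_{n+1}\), without disturbing the increments along a given geodesic. The inequality \(|Y_{n}|<|Z_{n}|\) provides the necessary room.

\begin{lem}\label{lem:solve}
There are constants \(\kappa_{n}\) and \(\ell_{n}^{\ast}\), depending only on \(|Y_{n}|\) and \(|Z_{n}|\), such that the following holds if \(\ell_{n}\geq\ell_{n}^{\ast}\). For every geodesic \eqref{eq:geod} and every \(K_{n}\)-invariant \(s\in\ell^{2}(G)\), there is a \(K_{n}\)-invariant \(f\in\ell^{2}(G)\) such that:
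\begin{enumerate}
\item \(J_{n}f-s\) is \(Y_{n}\)-invariant.
\item \(f\) vanishes on \(p_{i}X_{n}\) whenever \(n_{i}=n\).
\item \(\|f\|\leq\kappa_{n}\ell_{n}^{-1/2}\|s\|\).
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
Drop the index \(n\). Put \(M\coloneqq|Y|\) and \(d\coloneqq|Z|\), so that \(M<d\), and assume \(\ell\geq21\). We may work on each left coset of \(V\) separately. Modulo \(K\), we identify this coset with \(U\coloneqq W\ast Z\), which is the edge set of the Bass--Serre tree of \(U\). We call the vertices \(aZ\) {\bf nodes}, and view each node as a set of \(d\) edges.

The {\bf leg} of \(g\in U\) is the path from \(gW\) to \(guW\). It passes through the \(\ell\) nodes \(gt_{j}Z\), and \(Jf(g)\) is the sum of the increments of \(f\) across these nodes. The {\bf star} of \(gY\) is the union of the \(M\) legs of its elements. These legs meet only at the center \(gW\). Condition (1) says that \(Jf-s\) takes the same value on all legs of each star.

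\smallskip

\emph{Step 1: how stars overlap.} Suppose that two distinct edges \(a,a'\) at a \(W\)-vertex lie in a common star. Then \(a^{-1}a'\) is either a nontrivial element of \(Y\) or some \(x_{j}^{\pm1}\). All these elements are distinct, so the pair \(\{a,a'\}\) determines the star.

Moreover, if three edges at a \(W\)-vertex lie pairwise in common stars, then they lie in one star. Indeed, if a product of three of the above elements is trivial, then by parity it has zero or two factors \(x_{j}^{\pm1}\). The second case is impossible, as the \(Y\)-coordinate would be nontrivial.

Root the tree at a \(W\)-vertex. The apex of a star is its vertex nearest to the root. A node of a star is {\bf upper} in that star if it is equal or adjacent to the apex, and {\bf lower} otherwise. Each leg has at most two upper nodes. A node is lower in a star exactly when that star contains the first two edges from the node towards the root. The two observations above give:
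\begin{enumerate}
\item[(a)] Every node is lower in at most one star.
\item[(b)] At most one upper node of a given star is lower in some other star.
\end{enumerate}
For (b), two such nodes would be adjacent to the apex. Their edges to the apex, together with the edge from the apex towards the root, would lie pairwise in common stars. The last edge would then belong to the given star, which is absurd.

\smallskip

\emph{Step 2: forbidden nodes.} Call a node {\bf forbidden} if it lies in \(p_{i}X\) for some \(i\) of level \(n\). Since \(V\cap X=K\times Z\), each \(i\) accounts for at most one forbidden node. Call a star {\bf irregular} if one of its lower nodes is forbidden, and {\bf regular} otherwise. The {\bf free} nodes of a leg are those that are lower in its star and not forbidden. Let \(\nu(g)\) be their number for the leg of \(g\).

By \eqref{eq:rel}, the ends of any two legs of a star are at \(\dist\) at most one. So any two edges of a star lie on a closed path of length at most \(2\ell+1\), and the star has \(\dist\)-diameter at most \(\ell\). As \(\dist(p_{i},p_{j})=|i-j|\), a star contains at most \(\ell+3\) forbidden nodes. We can therefore select one leg in each irregular star so that all its other legs satisfy
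\[\nu\geq\ell-2-(\ell+3)/2\geq\ell/3.\]
In a regular star, all legs satisfy \(\nu\geq\ell-2\). We also need the following bound.
\begin{enumerate}
\item[(c)] At most \(4\ell\) irregular stars share a node with a given leg.
\end{enumerate}
Indeed, by (a) these stars have distinct forbidden lower nodes. The corresponding points \(p_{i}\) are within \(\dist\) at most \(3\ell+4\) of each other.

\smallskip

\emph{Step 3: an approximate solution.} Given \(s\in\ell^{2}(U)\), define \(\tilde{s}\) by subtracting a constant on each star. On a regular star we subtract the mean of \(s\) over its legs. On an irregular star we subtract the value of \(s\) on the selected leg. For each \(g\) with \(\tilde{s}(g)\neq0\), put \(\tau(g)\coloneqq\tilde{s}(g)/\nu(g)\), and place the function
\[\tfrac{1}{2}\tau(g)\big(\delta_{gt_{j}z_{j}}-\delta_{gt_{j}}\big)\]
on every free node \(gt_{j}Z\) of the leg of \(g\). Let \(Rs\) be the sum of all these functions. By (a) their supports are disjoint, so
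\begin{equation}\label{eq:R}
\|Rs\|^{2}=\sum_{g:\,\tilde{s}(g)\neq0}\frac{\tilde{s}(g)^{2}}{2\nu(g)}\leq\frac{3}{2\ell}\|\tilde{s}\|^{2}\leq\frac{6M}{\ell}\|s\|^{2}.
\end{equation}
Write \(J=J_{\mathrm{low}}+J_{\mathrm{up}}\), by splitting the nodes of each leg into lower and upper ones. By (a), \(J_{\mathrm{low}}Rs=\tilde{s}\).

\smallskip

\emph{Step 4: the error contracts.} Let \(f\) be in the range of \(R\), with coefficients \(\tau(g)\). By (b), the function \(J_{\mathrm{up}}f\) is nonzero on at most one leg of each star \(\Sigma\). Its value \(\sigma_{\Sigma}\) on that leg is the increment of \(f\) across a single node. The first equality in \eqref{eq:R} gives
\begin{equation}\label{eq:two}
\|RJ_{\mathrm{up}}f\|^{2}\leq\frac{1-1/M}{2(\ell-2)}\sum_{\Sigma\text{ regular}}\sigma_{\Sigma}^{2}+\frac{3M}{2\ell}\sum_{\Sigma\text{ irregular}}\sigma_{\Sigma}^{2}.
\end{equation}
The function \(f\) has mean zero on every node \(N\), and the \(z_{j}\) are equidistributed. So the squared increments of \(f\) across \(N\), over all legs through \(N\), add up to
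\[\sum_{j=1}^{\ell}\sum_{a\in N}\big(f(az_{j})-f(a)\big)^{2}=\frac{2d\ell}{d-1}\sum_{a\in N}f(a)^{2}.\]
Hence the first sum in \eqref{eq:two} is at most \(2d\ell\|f\|^{2}/(d-1)\).

For the second sum, note that \(|\sigma_{\Sigma}|\leq|\tau(g)|\) for some leg \(g\) sharing a node with \(\Sigma\), whenever \(\sigma_{\Sigma}\neq0\). Also \(\|f\|^{2}\geq(\ell/6)\sum_{g}\tau(g)^{2}\). By (c), the second sum is at most \(24\|f\|^{2}\). Altogether,
\[\|RJ_{\mathrm{up}}f\|^{2}\leq\Big(\frac{M-1}{M}\cdot\frac{d}{d-1}\cdot\frac{\ell}{\ell-2}+\frac{36M}{\ell}\Big)\|f\|^{2}.\]
Since \(M<d\), there are \(\theta<1\) and \(\ell^{\ast}\geq21\), depending only on \(M\) and \(d\), such that the constant here is at most \(\theta^{2}\) whenever \(\ell\geq\ell^{\ast}\).

\smallskip

Now put \(f^{(0)}\coloneqq Rs\) and \(f^{(j+1)}\coloneqq-RJ_{\mathrm{up}}f^{(j)}\), and let \(f\coloneqq\sum_{j}f^{(j)}\). Modulo \(Y\)-invariant functions, we have \(J_{\mathrm{low}}f^{(0)}\equiv s\) and \(J_{\mathrm{low}}f^{(j+1)}\equiv-J_{\mathrm{up}}f^{(j)}\). Summing gives (1). Property (2) holds because only free nodes were used, and (3) holds with \(\kappa=\sqrt{6M}/(1-\theta)\).
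\end{proof}

We now fix the parameters. Put \(a_{n}\coloneqq(1+\sqrt{2}\kappa_{n})|K_{n}|^{1/2}\), a number that does not depend on any \(\ell_{j}\). Choose \(\ell_{n}\geq\ell_{n}^{\ast}\), divisible by \(|Z_{n}|-1\), so large that
\begin{equation}\label{eq:eps}
\epsilon_{n}\coloneqq\kappa_{n}\ell_{n}^{-1/2}\leq\min\Big\{\frac{1}{2},\frac{1}{(n+1)a_{n+1}}\Big\}.
\end{equation}
Given a geodesic and a \(K_{n}\)-invariant \(f_{n}\), we can apply Lemma~\ref{lem:solve} to \(s=f_{j+1}(\,\cdot\,u_{j})\) successively for \(j=n-1,\dotsc,0\). This produces \(f_{n-1},\dotsc,f_{0}\) with \(\|f_{j}\|\leq\epsilon_{j}\|f_{j+1}\|\). We call this {\bf descending} from \(f_{n}\).

\subsection{Two cocycles}

The first cocycle controls the letters \(s_{i}\) of a geodesic.

\begin{lem}\label{lem:rel}
There is a cocycle \(b\) for \(\lambda\), with values in the \(K_{0}\)-invariant functions of \(\ell^{2}(G)\), with the following property. If a geodesic for \(g\) has \(q\geq1\) letters of level \(n\), then
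\[\|b(g)\|\geq n\qquad\text{and}\qquad\|b(g)\|\geq\frac{\sqrt{q}}{(1+2\ell_{n})|K_{n}|^{1/2}}.\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:rel}]
Let \(\mathcal{F}\) be the space of \(K_{0}\)-invariant \(f\in\ell^{2}(G)\) for which there is an \(H\)-invariant \(\xi_{f}\in\R^{G}\) with
\[\xi_{f}(gx)-\xi_{f}(g)=f(gx)-f(g),\qquad g\in G,\ x\in X_{0}.\]
Since \(H\) and \(X_{0}\) generate \(G\), the difference \(\xi_{f}(g)-\xi_{f}(e)\) is a fixed finite linear combination of values of \(f\). Hence \(\mathcal{F}\) is closed and stable under \(\lambda\), and there is \(b(g)\in\mathcal{F}\) with
\[\langle b(g),f\rangle=\xi_{f}(g)-\xi_{f}(e),\qquad f\in\mathcal{F}.\]
This formula shows that \(b(gg')=b(g)+\lambda(g)b(g')\).

\smallskip

Fix a geodesic for \(g\), and a nonempty set \(I\) of indices of level \(n\). Let \(\varphi\coloneqq\sum_{i\in I}\mathbf{1}_{p_{i}s_{i}K_{n}}\). Apply Lemma~\ref{lem:solve} to \(s=-J_{n}\varphi\), call the solution \(f'\), and set \(f_{n}\coloneqq\varphi+f'\). Put \(v\coloneqq0\) and \(f_{j}\coloneqq0\) for \(j>n\), and descend from \(f_{n}\). These functions are compatible, so \(f_{0}\in\mathcal{F}\).

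By Lemma~\ref{lem:solve}(2), the function \(\xi\) of \eqref{eq:xi} has increment \(1\) along \(s_{i}\) for \(i\in I\), and increment \(0\) along every other letter of the geodesic. Thus
\[|I|=\langle b(g),f_{0}\rangle\leq\epsilon_{0}\dotsm\epsilon_{n-1}\|f_{n}\|\,\|b(g)\|.\]
Take \(|I|=q\). Then \(\|f_{n}\|\leq(1+2\ell_{n})(q|K_{n}|)^{1/2}\), which gives the second bound. Next take \(|I|=1\). Every edge of the Bass--Serre tree lies in exactly \(2\ell_{n}\) legs, once in each, so \(\|J_{n}\varphi\|^{2}=2\ell_{n}|K_{n}|\). Hence \(\|f_{n}\|\leq a_{n}\), and the first bound follows from \eqref{eq:eps}.
\end{proof}

The second cocycle controls the letters \(h_{i}\).

\begin{lem}\label{lem:fol}
There is a cocycle \(c\) for \(\bigoplus_{N\geq1}\rho\) such that:
\begin{enumerate}
\item \(c\) is proper on \(H\), and for \(h\in H\) every coordinate of \(c(h)\) is supported in \(H\).
\item The \(N\)-th coordinate of \(c\) takes values in a subrepresentation that embeds in \(\ell^{2}(G/D_{N})\).
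\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:fol}]
Enumerate \(H\). By amenability there are finite sets \(F_{N}=F_{N}D_{N}\subset H\) such that \(v_{N}\coloneqq|F_{N}|^{-1/2}\mathbf{1}_{F_{N}}\) satisfies \(\|\rho(h)v_{N}-v_{N}\|\leq2^{-N}\) for the first \(N\) elements \(h\). To obtain them, multiply a sufficiently invariant right F{\o}lner set by \(D_{N}\).

Put \(v\coloneqq v_{N}\) and \(f_{n}\coloneqq v_{N}\) for \(n\geq N\), and descend from \(f_{N}\), using the trivial geodesic. These functions are compatible. Let \(\xi\) be as in \eqref{eq:xi}, and let \(c_{N}(g)\) be the orthogonal projection of \(\rho(g)\xi-\xi\) onto the closed span of \(\rho(G)v_{N}\). Then \(c_{N}\) is a cocycle, and
\[c_{N}(h)=\rho(h)v_{N}-v_{N}\quad(h\in H),\qquad\|c_{N}(x)\|\leq2\|f_{0}\|\leq2^{1-N}\quad(x\in X_{0}).\]
So \(c\coloneqq\bigoplus_{N}c_{N}\) is square-summable on a generating set of \(G\), and hence on all of \(G\). Since \(\|c_{N}(h)\|^{2}=2\) for \(h\in H\setminus F_{N}^{-1}F_{N}\), we get (1).

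The map \(\delta_{gD_{N}}\mapsto\rho(g)v_{N}\) is equivariant, and it is bounded because \(v_{N}\) has finite support. Its polar decomposition gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
We first show that \(b\oplus c\) is proper. Suppose that \(\|b(g)\|\) and \(\|c(g)\|\) are at most \(r\), and take a geodesic \eqref{eq:geod} for \(g\). By Lemma~\ref{lem:rel}, the levels \(n_{i}\) and the length \(k\) are bounded in terms of \(r\). So there are finitely many possibilities for \((s_{1},\dotsc,s_{k})\).

Put \(q_{0}\coloneqq e\) and \(q_{i}\coloneqq p_{i}s_{i}\). The cocycle identity gives
\[c(g)=\sum\nolimits_{i=0}^{k}\rho(q_{i})c(h_{i})+\sum\nolimits_{i=1}^{k}\rho(p_{i})c(s_{i}).\]
The terms of the first sum are supported in the pairwise distinct cosets \(Hq_{i}^{-1}\), so they are orthogonal. Hence each \(\|c(h_{i})\|\) is bounded in terms of \(r\). By Lemma~\ref{lem:fol}(1), there are finitely many possibilities for the \(h_{i}\), and therefore for \(g\).

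\smallskip

It remains to fit \(b\oplus c\) into a single copy of \(\lambda\). Its linear part embeds in
\[\ell^{2}(G/K_{0})\oplus\bigoplus\nolimits_{N\geq1}\ell^{2}(G/D_{N}).\]
The summands are cut out of \(\lambda\) by the averaging projections of the finite subgroups \(K_{0},D_{N}\leq H\). The traces of these projections add up to \(1/|K_{0}|+\sum_{N\geq1}1/|D_{N}|<1\). The real group von Neumann algebra of \(H\) is a factor, so in it these projections are equivalent to pairwise orthogonal ones. The displayed representation therefore embeds in \(\lambda\), and we obtain a proper cocycle \(b'\colon G\to\ell^{2}(G)\). The function \(\xi(g)\coloneqq b'(g^{-1})(e)\) satisfies \(b'(g)=\lambda(g)\xi-\xi\).
\end{proof}

\section{Assembly of the proofs}\label{sct:final}

\begin{proof}[Proof of Theorem~\ref{mthm3}]
Suppose that \(G\) contains a folding scheme and has an invariant random spanning tree \(\cT\). After discarding finitely many terms of the scheme, we may assume that \(\sum_{n}\eta_{n}<1/4\). Choose the points \(\pi(\alpha)\) as in Section~\ref{sct:fold}. There is a finite set \(F\) of pairs in \(G\) such that, with probability at least \(7/8\), the \(\cT\)-path from \(\pi(D_{0})\) to \(\pi(X_{0})\) uses only edges in \(F\).

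Since \(|K_{n}|\to\infty\), we can choose \(n\) with \(2|F|/|K_{n}|\leq1/8\). Let \(\cS\) be given by Lemma~\ref{lem:sparse} for this \(n\). By Lemma~\ref{lem:rank}(1),
\[r_{0}\leq\PP\big(w_{0}(e)\neq0\big)\leq1/8+2|F|/|K_{n}|\leq1/4.\]
Proposition~\ref{prop:step} now gives \(r_{n}<1/2\), whereas \(r_{n}\geq1/2\) by the choice of \(\cS\). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm1}]
Let \(G\) be the group of Section~\ref{sct:group}, with parameters as in \eqref{eq:eps}. By Proposition~\ref{prop:group} and Theorem~\ref{mthm3}, it is finitely generated and not treeable. By Proposition~\ref{prop:proper}, it has a proper \(\ell^{2}\)-cocycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm2}]
Let \(\Lambda\leq G\) be nonamenable, and suppose that \(\beta_{1}^{(2)}(\Lambda)=0\). Then \(H^{1}(\Lambda,\ell^{2}(\Lambda))=0\) by \cite[Cor.~2.4]{PT}. By spectral gap, every cocycle of \(\Lambda\) into a multiple of its regular representation is then bounded. This contradicts properness, and proves the first assertion.

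\smallskip

For the second, let \(\cU(\Lambda)\) be the algebra of operators affiliated with the group von Neumann algebra of \(\Lambda\), and put \(\cU\coloneqq\cU(G)\). We use the following facts from \cite[\S2]{PT}. The \(\ell^{2}\)-Betti numbers of a subgroup are the dimensions of its homology with coefficients in \(\cU\). Cohomology is dual to homology, and it vanishes when its dimension is zero.

We first show that \(\beta_{2}^{(2)}(G)=0\). The groups \(H\) and \(L\) are amenable, and \(P_{n}\) and \(Q_{n}\) have rational cohomological dimension at most one. By the Mayer--Vietoris sequences, \(\beta_{2}^{(2)}(G)\) is the dimension of the kernel of
\[\bigoplus\nolimits_{n}H_{1}(Q_{n},\cU)\longrightarrow\bigoplus\nolimits_{n}H_{1}(P_{n},\cU).\]
This map is triangular. By duality, it suffices to show that each restriction map \(H^{1}(P_{n},\cU)\to H^{1}(Q_{n},\cU)\) has a cokernel of dimension zero.

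As \(L_{n}\) is amenable, every class in \(H^{1}(Q_{n},\cU)\) is represented by a cocycle vanishing on \(L_{n}\). This cocycle is determined by its values on the finite group \(E_{n}\). After cutting by a projection of trace arbitrarily close to one, it takes values in \(\ell^{2}(G)\). On \(E_{n}\) it is then the coboundary of a \(K_{n}\)-invariant vector \(f_{n+1}\), and the function \(f_{n}\) supplied by Lemma~\ref{lem:solve} extends it to \(P_{n}\). Thus \(\beta_{2}^{(2)}(G)=0\).

Finally, \(H\) has rational cohomological dimension at most two and \(L\) at most one. So the trivial \(\mathbb{Q}G\)-module has a projective resolution \(0\to M_{2}\to M_{1}\to M_{0}\), and \(\beta_{k}^{(2)}(\Lambda)=0\) for all \(\Lambda\leq G\) and \(k\geq3\). The module \(H_{2}(G,\cU)\) has dimension zero and lies in a projective \(\cU\)-module, so it is zero. The natural map \(\cU(\Lambda)\otimes_{\Lambda}\mathbb{Q}G\to\cU\) is injective, and hence so is \(\cU(\Lambda)\otimes_{\Lambda}M_{2}\to\cU\otimes_{G}M_{2}\). Therefore \(H_{2}(\Lambda,\cU(\Lambda))\) embeds in \(H_{2}(G,\cU)=0\).
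\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bern}]
Let \(G\) and \(\xi\) be as in Theorem~\ref{mthm1}, and let \(t>0\). The Koopman representation \(\varkappa\) of the shift on \((\R^{G},\mu_{t\xi})\) satisfies
\[\langle\varkappa(g)\mathbf{1},\mathbf{1}\rangle=\exp\big(-t^{2}\|\lambda(g)\xi-\xi\|^{2}/8\big)\longrightarrow0\quad\text{as }g\to\infty.\]
Every matrix coefficient of bounded functions is dominated by a multiple of this one, so the shift is of zero type.

This shift is the nonsingular Gaussian action of the affine action defined by \(t\xi\); see \cite[\S1]{BV}. That affine action has no fixed point. Its linear part \(\lambda\) is mixing, and has stable spectral gap because \(G\) is nonamenable. Under these hypotheses, \cite[Thm.~C]{AIM} says that the Gaussian action is strongly ergodic of type \(\mathrm{III}_{1}\) for all sufficiently small \(t\).
\end{proof}

\begin{thebibliography}{99}

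\bibitem{AS} S.~Adams and R.~Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. 112 (1990), 271--287.

\bibitem{AIM} Y.~Arano, Y.~Isono and A.~Marrakchi, \emph{Ergodic theory of affine isometric actions on Hilbert spaces}, Geom. Funct. Anal. 31 (2021); arXiv:1911.04272.

\bibitem{AK} N.~Avraham-Re'em and Z.~Kosloff, \emph{Asymmetry of \(\ell^{2}\)-cohomology via skewed F{\o}lner geometry}, arXiv:2605.12360.

\bibitem{BCV} B.~Bekka, P.-A.~Cherix and A.~Valette, \emph{Proper affine isometric actions of amenable groups}, in: Novikov conjectures, index theorems and rigidity, Vol.~2, Cambridge Univ. Press, 1995, 1--4.

\bibitem{BV} T.~Berendschot and S.~Vaes, \emph{Nonsingular Bernoulli actions of arbitrary Krieger type}, Anal. PDE 15 (2022); arXiv:2005.06309.

\bibitem{BK} M.~Bourdon and B.~Kleiner, \emph{Some applications of \(\ell_{p}\)-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 9 (2015), 435--478.

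\bibitem{CGMT} C.~Conley, D.~Gaboriau, A.~Marks and R.~Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.

\bibitem{Du} M.~J.~Dunwoody, \emph{An inaccessible group}, in: Geometric group theory, Vol.~1, Cambridge Univ. Press, 1993, 75--78.

\bibitem{Ga00} D.~Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000), 41--98.

\bibitem{Ga02} D.~Gaboriau, \emph{Invariants \(\ell^{2}\) de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem{Hj} G.~Hjorth, \emph{A lemma for cost attained}, Ann. Pure Appl. Logic 143 (2006), 87--102.

\bibitem{Ly} R.~Lyons, \emph{Determinantal probability measures}, Publ. Math. IH\'ES 98 (2003), 167--212.

\bibitem{OW} D.~Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980), 161--164.

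\bibitem{PP} R.~Pemantle and Y.~Peres, \emph{Nonamenable products are not treeable}, Israel J. Math. 118 (2000), 147--155.

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011), 561--592.

\bibitem{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{TT} A.~Tserunyan and R.~Tucker-Drob, \emph{Amenable subrelations of treeable equivalence relations and applications to anti-treeability}, arXiv:2610.32038.

\end{thebibliography}

\end{document}
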